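# Tori and aspherical manifolds need exponentially many vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every triangulation of a closed aspherical $n$-manifold has at least $2^{n/2-1}$ vertices. In particular, the minimum number of vertices in a triangulation of the $n$-torus is $2^{\Theta(n)}$. The best previous lower bound was $e^{\Omega(\sqrt n)}$. Up to homotopy, our exponent is sharp: the smallest simplicial complex homotopy equivalent to the $n$-torus has $2^{n/2+o(n)}$ vertices. This disproves a conjecture of Lee, Lim and Nevo. We also triangulate $\mathbb{CP}^n$ with $e^{O(\sqrt n)}$ vertices, which is optimal up to the constant in the exponent.

## 1. Introduction

Let $v(X)$ be the least number of vertices of a simplicial complex homeomorphic to $X$. Let $\operatorname{ct}(X)\le v(X)$ be the least number of vertices of a complex homotopy equivalent to $X$. This is the *covering type* of Karoubi and Weibel [KW].

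### Previous results

For projective spaces and tori, the known lower bounds were for a long time only quadratic in the dimension [AM]. Adiprasito, Avvakumov and Karasev [AAK] used set systems with an exchange property to give subexponential triangulations of $\mathbb{RP}^n$. Frankl, Pach and Pálvölgyi [FPP] improved their bound to $e^{O(\sqrt{n\log n})}$. Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [FH+] proved $v(\mathbb{RP}^n)=e^{\Theta(\sqrt n)}$. They also proved the lower bound $e^{\Omega(\sqrt n)}$ for the covering types of $\mathbb{CP}^n$ and of all closed aspherical $n$-manifolds.

For the torus $T^n$ and for $\mathbb{CP}^n$, this leaves
$$e^{\Omega(\sqrt n)}\le \operatorname{ct}(T^n)\le v(T^n)\le 2^{n+1}-1,\qquad e^{\Omega(\sqrt n)}\le v(\mathbb{CP}^n)\le e^{O(n\log n)}.$$
The upper bounds are due to Kühnel and Lassmann [KL] and to Datta and Spreer [DS], respectively. Lutz [Lu, Conjecture 21] conjectured that $v(T^n)=2^{n+1}-1$. Lee, Lim and Nevo [LLN] proved this for $n=3$. As an approach to general $n$, they conjectured that every complex with the cohomology ring of $T^n$ has at least $2^{n+1}-1$ vertices [LLN, Section 4].

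### New results

For a simplicial complex $K$, let $D(K)$ be one plus the maximum degree of its graph. Thus $K$ has at least $D(K)$ vertices.

**Theorem 1.**

(a) *If a finite complex $K$ has $n$ classes in $H^1(K;\mathbb Q)$ with nonzero product, then $D(K)\ge 2^{(n-1)/2}$.*

(b) *For all large $n$, some complex homotopy equivalent to $T^n$ has at most $8n^6e^{\sqrt{2n\ln n}}\,2^{n/2}$ vertices.*

*Consequently $v(T^n)=2^{\Theta(n)}$ and $\operatorname{ct}(T^n)=2^{n/2+o(n)}$. The conjecture of Lee, Lim and Nevo fails for all large $n$.*

**Theorem 2.** *Let $M$ be a closed aspherical $n$-manifold. Give its universal cover $X$ a proper metric invariant under deck transformations.*

(a) *In every open cover of $X$ by sets of uniformly bounded diameter, some member meets at least $2^{n/2-1}$ members, counting itself.*

(b) *Every finite complex $K$ homotopy equivalent to $M$ has $D(K)\ge 2^{n/2-1}$.*

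For $X=\mathbb R^n$, part (a) is a companion to Lebesgue's covering theorem, which gives $n+1$ members with a common point. The optimal bound in (a) for $\mathbb R^n$ is $2^{n/2+o(n)}$, as one sees by pulling back the open vertex stars of the universal cover of the complex in Theorem 1(b).

**Theorem 3.** *For $n\geq2$, the space $\mathbb{CP}^{n-1}$ has a triangulation with at most $2^{20\sqrt n}$ vertices. With the lower bound of [FH+], this gives $v(\mathbb{CP}^n)=e^{\Theta(\sqrt n)}$.*

We do not decide Lutz's exact conjecture. Theorem 1(b) shows that a proof of it must use more than the homotopy type of the triangulation.

The lower bounds come from one statement about arbitrary complexes. For an integer $R\ge1$, the Rips complex $K^{[R]}\supseteq K$ consists of the sets of vertices with pairwise graph distance at most $R$.

**Theorem 4.** *For every integer $m\ge1$ there is $R=R(m)$ with the following property. If $K$ is a finite complex with $D(K)<2^{m/2}$, then the inclusion $K\to K^{[R]}$ factors up to homotopy through a CW complex of dimension at most $m$.*

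The idea of using entropy to bound Morse indices in this subject is due to [FH+]. They work with probability measures on the vertices and obtain dimension $O(\log^2N)$ for $N$ vertices. We work instead on a space of reversible Markov chains, and require the spectral gap to exceed a specific function of the entropy of one step. This removes a logarithm, replaces $N$ by the degree, and gives the sharp constant.

Sections 2 and 3 prove the lower bounds. Sections 4 and 5 give the two constructions and can be read independently.

## 2. Proof of Theorem 4

We use the following standard consequence of Morse theory.

**Lemma 5.** *Let $\Omega$ be a bounded open subset of a finite-dimensional real affine space, and let $\Phi:\Omega\to\mathbb R$ be smooth with compact sublevel sets. Suppose that at every point the Hessian of $\Phi$ is positive semidefinite on a subspace of codimension at most $m$. Then $\Omega$ is homotopy equivalent to a CW complex of dimension at most $m$.*

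*Proof.* By Sard's theorem, adding a generic linear function makes $\Phi$ a Morse function. This preserves the Hessian and, since $\Omega$ is bounded, the compactness of sublevel sets. All critical points have index at most $m$. Apply [Mi, Theorem 3.5]. ∎

### 2.1. A space of Markov chains

Let $D$ be the largest integer less than $2^{m/2}$. Fix $L$ with $\ln D<L<\frac m2\ln2$, and put
$$\theta_0=2-e^{2L/m}\in(0,1),\qquad \varepsilon=\theta_0/2,\qquad \tau=e^{-L/\varepsilon}.$$
Choose an integer $R$ with $\theta_0\tau^2R^2\ge1$. These constants depend only on $m$.

Let $V$ be the vertex set of $K$. We may assume $|V|\ge2$. Let $\Pi$ be the set of symmetric matrices $p=(p_{uv})_{u,v\in V}$ with positive entries summing to $1$. It is bounded and open in its affine span. Write $H$ for Shannon entropy, with natural logarithms, and define
$$\mu_u=\sum_vp_{uv},\qquad h=H(\mu),\qquad g=H(p)-H(\mu),\qquad \theta=2-e^{2g/m}.$$
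Let $b$ be the sum of $p_{uv}$ over ordered pairs of distinct nonadjacent vertices. All these functions extend continuously to $\overline\Pi$.

The number $g$ is the conditional entropy of $v$ given $u$ when $(u,v)$ has law $p$. Hence $g\le\ln D$ wherever $b=0$. By compactness there is $\delta\in(0,R^{-2}]$, depending on $K$, such that $b<\delta$ implies $g<L$.

Define quadratic forms on $\mathbb R^V/\mathbb R\mathbf 1$ by
$$\mathcal E(f)=\frac12\sum_{u,v}p_{uv}(f_u-f_v)^2,\qquad \operatorname{Var}(f)=\sum_u\mu_uf_u^2-\Big(\sum_u\mu_uf_u\Big)^2,$$
and put $S=\mathcal E-\theta\operatorname{Var}$. Our space is the open set
$$\Omega=\{p\in\Pi:\ b<\delta,\ \ g>\varepsilon h,\ \ S\text{ is positive definite}\}.$$
On $\Omega$ we have $0<g<L$, and therefore
$$\theta_0<\theta<1,\qquad h<L/\varepsilon. \tag{1}$$

### 2.2. The inclusion factors through $\Omega$

For $p\in\Omega$, call a vertex $u$ *heavy* if $\mu_u>\tau$. A heavy vertex exists, because $\max_u\mu_u\ge e^{-h}>\tau$.

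Any two heavy vertices $u,v$ are at distance at most $R$. Otherwise the nonconstant function $f=\min\{\operatorname{dist}(u,\cdot),R\}$ would satisfy
$$\mathcal E(f)\le\tfrac12(1+\delta R^2)\le1,\qquad \operatorname{Var}(f)\ge\mu_u\mu_vR^2>\tau^2R^2,$$
giving $S(f)<0$. Thus normalizing the vector $(\max\{\mu_u-\tau,0\})_{u\in V}$ to have sum $1$ defines a continuous map $r:\Omega\to K^{[R]}$.

View each point $x\in K$ as a probability vector on $V$. Fix $0<s<\min\{\delta/2,\tau\}$ and put
$$\tilde x=(1-s)x+\frac{s}{|V|}\mathbf 1,\qquad \iota(x)_{uv}=\tilde x_u\tilde x_v.$$
At $\iota(x)$ we have $b\le2s<\delta$, $g=h>0$, $\theta<1$ and $\mathcal E=\operatorname{Var}$. Hence $\iota$ maps $K$ into $\Omega$. Every heavy vertex of $\iota(x)$ lies in the support of $x$. So $r\iota$ is homotopic to the inclusion by a straight-line homotopy.

### 2.3. The homotopy dimension of $\Omega$

Compute determinants in a fixed basis of $\mathbb R^V/\mathbb R\mathbf 1$, and set
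$$\Phi=-\ln\det S-\ln(g-\varepsilon h)-\ln(\delta-b)-\sum_{u,v}\ln p_{uv}.$$
The arguments of the logarithms are continuous and bounded on $\overline\Omega$. At each boundary point of $\Omega$, one of them vanishes. Hence $\Phi$ has compact sublevel sets. It remains to check the Hessian condition of Lemma 5.

Fix $p\in\Omega$ and a tangent direction $\dot p$, that is, a symmetric matrix with entries summing to zero. Dots denote derivatives at $t=0$ along the line $p+t\dot p$. Inner products and norms are those of $L^2(\mu)$. Put $a_u=\dot\mu_u/\mu_u$. The function $a$ has mean zero and depends linearly on $\dot p$. Differentiation gives
$$\ddot h=-\|a\|^2,\qquad \ddot g=\|a\|^2-\sum_{u,v}\frac{\dot p_{uv}^2}{p_{uv}}.$$

**The spectral gap makes $g$ concave, with a margin.** Since $S(a)\ge0$,
$$\sum_{u,v}p_{uv}(a_u+a_v)^2=4\|a\|^2-2\mathcal E(a)\le(4-2\theta)\|a\|^2.$$
Also $\sum_{u,v}\dot p_{uv}(a_u+a_v)=2\|a\|^2$. The Cauchy–Schwarz inequality therefore gives $\sum\dot p_{uv}^2/p_{uv}\ge\frac{2}{2-\theta}\|a\|^2$. Thus
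$$-\ddot g\ge\frac{\theta}{2-\theta}\|a\|^2. \tag{2}$$
By (1), $\theta/(2-\theta)\ge\varepsilon$, so $\ddot g-\varepsilon\ddot h\le0$. Since $b$ and the $p_{uv}$ are linear, every term of $\Phi$ except possibly $-\ln\det S$ has nonnegative second derivative in every direction.

**The determinant term.** Impose the linear condition $\dot g=0$. Then $\dot\theta=0$, and (2) gives
$$\ddot\theta=-\frac2m(2-\theta)\ddot g\ge\frac{2\theta}{m}\|a\|^2. \tag{3}$$
For a fixed function $f$, the quantity $\mathcal E(f)$ is linear in $p$, and the second derivative of $\operatorname{Var}(f)$ is $-2\langle a,f\rangle^2$. Hence
$$\ddot S(f)=-\ddot\theta\operatorname{Var}(f)+2\theta\langle a,f\rangle^2. \tag{4}$$

At the point $p$, choose an orthonormal basis $(f_i)$ of the mean-zero functions that diagonalizes $S$. Put $w_i=1/S(f_i)>0$ and $W=\sum_iw_i$. By (3) and (4),
$$
\begin{aligned}
\frac{d^2}{dt^2}\big(-\ln\det S\big)
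&=\operatorname{tr}\big((S^{-1/2}\dot SS^{-1/2})^2\big)-\operatorname{tr}(S^{-1}\ddot S)\\
&\ge-\sum_iw_i\ddot S(f_i)\\
&\ge2\theta\Big(\frac Wm\|a\|^2-\sum_iw_i\langle a,f_i\rangle^2\Big)\\
&=2\theta\sum_i\Big(\frac Wm-w_i\Big)\langle a,f_i\rangle^2.
\end{aligned}
$$
At most $m-1$ indices satisfy $w_i>W/m$. Impose $\langle a,f_i\rangle=0$ for each of them. The last sum is then nonnegative.

We have imposed at most $m$ linear conditions on $\dot p$ in total. Lemma 5 applies, and Theorem 4 follows from §2.2. ∎

## 3. The lower bounds

### Proof of Theorem 1(a)

The case $n=1$ is trivial. Suppose that $n\ge2$ and $D(K)<2^{(n-1)/2}$, and let $R=R(n-1)$. Suitable integer multiples of the given classes define a map $f:K\to\mathbb R^n/\mathbb Z^n$ that is nonzero on $H^n(\,\cdot\,;\mathbb Q)$.

For a positive integer $k$, let $T_k=\mathbb R^n/k\mathbb Z^n$, with its flat metric. Pull back the covering $T_k\to T_1$ along $f$. We obtain a finite covering $K_k\to K$ and a map $f_k:K_k\to T_k$. We have $D(K_k)=D(K)$. Finite coverings induce injections on rational cohomology, so $f_k$ is nonzero on $H^n(\,\cdot\,;\mathbb Q)$.

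There is $c>0$, independent of $k$, such that the image of each simplex under $f_k$ has diameter at most $c$. Take $k>10Rc$. The vertices of any simplex of $K_k^{[R]}$ map into a ball of radius $Rc<k/10$. Affine interpolation therefore defines a map $F:K_k^{[R]}\to T_k$. Its restriction to $K_k$ is within distance $2c$ of $f_k$, and so is homotopic to $f_k$.

By Theorem 4, $f_k$ factors up to homotopy through a complex of dimension at most $n-1$. This is a contradiction. ∎

### Proof of Theorem 2

(a) We may assume $n\ge3$. The space $X$ is contractible and has a cocompact group of isometries. Hence it is *uniformly contractible*: for each $d$ there is $d'$ such that every set of diameter at most $d$ contracts inside a set of diameter at most $d'$.

Suppose that a cover violates the claim. It is locally finite, and its nerve $K$ has $D(K)<2^{(n-2)/2}$. Let $R=R(n-2)$, and let $\varphi:X\to K$ be given by a subordinate partition of unity.

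Map each vertex of $K$ to a point of the corresponding member of the cover. The complex $K^{[R]}$ is finite-dimensional. By uniform contractibility we can extend this map, skeleton by skeleton, to $F:K^{[R]}\to X$ so that the images of simplices have uniformly bounded diameter. Then $F\varphi$ is at bounded distance from the identity.

Fix $o\in X$ and a large closed ball $B$ centered at $o$. Use homology with coefficients in $\mathbb F_2$. The boundary of the fundamental class in $H_n(X,X\setminus B)$ is a class in $H_{n-1}(X\setminus B)$. Its image in $H_{n-1}(X\setminus\{o\})$ is nonzero, because $H_n(X)=0$. So there are a finite $(n-1)$-complex $Z$ and a map $\zeta:Z\to X\setminus B$ that is nonzero on $H_{n-1}$ as a map into $X\setminus\{o\}$. Subdivide $Z$ so that the images of its simplices have diameter at most $1$.

Uniform contractibility, applied to the cells of $Z\times[0,1]$, gives a homotopy from $\zeta$ to $F\varphi\zeta$ whose tracks have diameter bounded independently of $B$. For large $B$, this homotopy avoids $o$.

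Let $K_0\subseteq K$ be the finite subcomplex induced by the members of the cover that meet $\zeta(Z)$. It contains $\varphi\zeta(Z)$. For large $B$, the set $F(K_0^{[R]})$ also avoids $o$. Thus $\zeta$ is homotopic in $X\setminus\{o\}$ to a composite
$$Z\to K_0\to K_0^{[R]}\to X\setminus\{o\}.$$
By Theorem 4, the middle map vanishes on $H_{n-1}$. This is a contradiction.

(b) A homotopy equivalence $M\to K$ lifts to an equivariant map $X\to\widetilde K$ of universal covers. This map is proper, since both actions are proper and cocompact. The preimages of the open vertex stars are therefore bounded. They fall into finitely many orbits, so they are uniformly bounded. Two of them meet only if the corresponding vertices are equal or adjacent. Since $D(\widetilde K)=D(K)$, part (a) applies. ∎

## 4. A small complex homotopy equivalent to the torus

Two random points of a high-dimensional unit ball are typically at distance about $\sqrt2$, although the diameter is $2$. We use this to discard atypical edges from the nerve of a random cover without changing the homotopy type. Throughout this section $n$ is large.

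For a lattice $\Lambda\subset\mathbb R^n$, write $T=\mathbb R^n/\Lambda$, and let
$$G=\{z:\ |z|<|z-\lambda|\text{ for all }\lambda\in\Lambda\setminus\{0\}\}$$
be its open Voronoi cell. It is convex, symmetric about $0$, and projects injectively to $T$.

**Lemma 6.** *There are a lattice $\Lambda$ and a convex polytope $C=-C\subset G$ such that:*

1. $\operatorname{vol}T/\operatorname{vol}C\le4n^4e^{\sqrt{2n\ln n}}\,2^{n/2}$;
2. *for every $y\in C$, a uniformly random $Y\in C$ satisfies $\Pr[y-Y\notin G]\le16n^{-4}$.*

*Proof.* We choose the lattice by the usual random coding argument (compare [Po]). Let $Y,Y'$ be independent uniform points of the unit ball $B$, and put $Z=Y-Y'$. Set $\beta=\sqrt{8\ln n/n}$ and $\rho=\sqrt{2+2\beta}$. The standard bound on spherical caps gives
$$\Pr[|Z|>\rho]\le\Pr[\langle Y,Y'\rangle<-\beta]\le e^{-n\beta^2/2}=n^{-4}.$$

The Minkowski–Hlawka theorem [Hl] implies the following. For any nonzero continuous $f\ge0$ with compact support and any $A>0$, some lattice of covolume $A$ satisfies $\sum_{\lambda\ne0}f(\lambda)\le2A^{-1}\int f$.

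Apply this to $f(z)=\Pr[|Z-z|\le\rho]$, whose integral is $\rho^n\operatorname{vol}B$, with $A=2n^4\rho^n\operatorname{vol}B$. If $|Z|\le\rho$ and $Z\notin G$, then $|Z-\lambda|\le\rho$ for some nonzero $\lambda\in\Lambda$. Hence $\Pr[Z\notin G]\le2n^{-4}$.

By Markov's inequality, the symmetric set
$$C_0=\{y\in B:\ \Pr[y-Y'\in G]\ge1-8n^{-4}\}$$
has volume at least $\frac34\operatorname{vol}B$. It is convex, since $y\mapsto\operatorname{vol}(B\cap(y-G))$ is log-concave by the Brunn–Minkowski inequality. Choose a symmetric convex polytope $C\subseteq C_0$ of volume at least $\frac12\operatorname{vol}B$. Property 2 follows. So does property 1, because $\rho^n\le2^{n/2}e^{n\beta/2}$.

Finally, for $y\in C$, property 2 and symmetry give a point $z$ with $y\pm z\in G$. Thus $y\in G$. ∎

Put $\eta=1/(128n)$ and $C'=(1-\eta)C$. Given a finite set $P\subset T$ and a point $x\in T$, let $K_x$ be the complex consisting of all sets
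$$\{x+y_1,\dots,x+y_k\}\subseteq P\quad\text{with } y_i\in C'\text{ and }y_i-y_j\in G\text{ for all }i,j.$$

**Lemma 7.** *There is a set $P$ with $|P|\le2n^2\operatorname{vol}T/\operatorname{vol}C$ such that every $K_x$ is a nonempty cone.*

*Proof.* Let $P$ be a Poisson process on $T$ of intensity $n^2/\operatorname{vol}C$. The size bound holds with probability at least $1/2$.

Fix $x_0\in T$, and write the points of $P\cap(x_0+C)$ as $x_0+y_1,\dots,x_0+y_k$, with $y_i\in C$. Call $x_0$ *good* if, for some $i$,
$$y_i\in(1-2\eta)C\quad\text{and}\quad y_i-y_j\in G\text{ for all }j. \tag{5}$$
With probability at least $1-2e^{-n^2/8}$ we have $n^2/2\le k\le2n^2$. Condition on such a $k$. Listed in random order, the $y_i$ are independent and uniform in $C$.

If $x_0$ is not good, then one of the following three properties holds for at least $k/3$ indices $i$:

- $y_i\notin(1-2\eta)C$;
- $y_i-y_j\notin G$ for some $j<i$;
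- $y_i-y_j\notin G$ for some $j>i$.

Expose the points in increasing order for the first two properties, and in decreasing order for the third. Given the previously exposed points, the next index has the property in question with probability at most $\max\{2n\eta,\,32n^{-2}\}\le1/64$. So the conditional probability that $x_0$ is not good is at most $3\cdot2^k\cdot64^{-k/3}=3\cdot2^{-k}$. Altogether, $x_0$ is good with probability $1-e^{-\Omega(n^2)}$.

Fix a maximal set $N\subset T$ for which the sets $x_0+\frac\eta2C$, $x_0\in N$, are disjoint. The sets $x_0+\eta C$ then cover $T$, and
$$|N|\le(2/\eta)^n\operatorname{vol}T/\operatorname{vol}C=e^{O(n\log n)}.$$
By the union bound, some $P$ satisfies the size bound and makes every point of $N$ good.

Now let $x=x_0+z$ with $x_0\in N$ and $z\in\eta C$, and take $y_i$ as in (5). Since $y_i-z\in C'$, the point $x_0+y_i$ is a vertex of $K_x$. Since $z+C'\subseteq C$, condition (5) shows that it can be added to every face of $K_x$. ∎

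### Proof of Theorem 1(b)

Take $P$ from Lemma 7 and let $K=\bigcup_{x\in T}K_x$. By Lemma 6, its number of vertices satisfies the required bound. We show that $K\simeq T$.

For a nonempty face $\sigma\in K$, let $U_\sigma=\{x\in T:\sigma\in K_x\}$. Fix $u\in\sigma$. Each $w\in\sigma$ can be written uniquely as $u+z_w$ with $z_w\in G$. All differences $z_w-z_{w'}$ lie in $G$, because $\sigma$ belongs to some $K_x$. It follows that
$$U_\sigma=\Big\{u-y:\ y\in\bigcap_{w\in\sigma}(C'-z_w)\Big\}.$$
Thus $U_\sigma$ is a nonempty convex polytope embedded in $T$.

Consider the compact polyhedron
$$Z=\bigcup_{\sigma}U_\sigma\times|\sigma|\ \subseteq\ T\times|K|.$$
Its fiber over $x\in T$ is the cone $K_x$. Its fiber over a point in the relative interior of $\sigma$ is $U_\sigma$. A surjection between compact polyhedra whose fibers are contractible polyhedra is a homotopy equivalence, by Smale's Vietoris theorem [Sm] and Whitehead's theorem. Hence $K\simeq Z\simeq T$. ∎

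## 5. Triangulating complex projective space

### 5.1. Exchange families

We use the weak exchange property of [FPP, Theorem 1]. Small families with this property were constructed from cographs in [FH+] and used there to triangulate real projective space. We include short proofs of the two facts we need. The new construction is in §5.2.

**Lemma 8.** *There is a downward closed family $\mathcal F\subseteq2^{[n]}$, containing all singletons, such that:*

1. $\sum_{A\in\mathcal F}10^{|A|}\le2^{20\sqrt n}$;
2. *for any disjoint nonempty $A,B\in\mathcal F$, some element of one can be added to the other to give a member of $\mathcal F$.*

*Proof.* Let $\Gamma_0$ be the one-vertex graph, and let $\Gamma_{j+1}$ be the complement of two disjoint copies of $\Gamma_j$. In every nonempty induced subgraph of $\Gamma_j$, each maximal clique meets each maximal independent set. Indeed, this property is preserved by disjoint unions and by complements.

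Choose $s=2^k$ with $\sqrt n\le s<2\sqrt n$. By induction, $\Gamma_{2k}$ has $s^2$ vertices, $4^{s-1}$ maximal cliques and $2^{s-1}$ maximal independent sets, and all these sets have size $s$. Identify $[n]$ with some of its vertices. Let $\mathcal F$ consist of the subsets of $[n]$ that are unions of a clique and an independent set. Then
$$\sum_{A\in\mathcal F}10^{|A|}\le8^s\,11^{2s}\le2^{20\sqrt n}.$$

Given disjoint nonempty $A,B\in\mathcal F$, enlarge the clique part of $A$ to a maximal clique in $A$. Enlarge the independent part of $B$ to a maximal independent set in $B$. These two sets are disjoint, so they cannot both be maximal in $A\cup B$. Extending one of them gives property 2. ∎

**Lemma 9.** *The simplex $\Delta=\{r\in\mathbb R_{\ge0}^n:\sum r_i=1\}$ has a triangulation $\mathcal T$ with vertices $\mathbf 1_A/|A|$, for nonempty $A\in\mathcal F$, in which adjacent vertices correspond to intersecting sets.*

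*Proof.* Consider the polytope $\operatorname{conv}\{\mathbf 1_A:A\in\mathcal F\}$. Its cone at the vertex $0$ is the positive orthant. Triangulate the complex of faces not containing $0$, without new vertices, and project radially to $\Delta$.

Suppose that $\mathbf 1_A$ and $\mathbf 1_B$ lie on a facet defined by $\langle c,\cdot\rangle\le1$, and that $A\cap B=\emptyset$. Delete from $A$ and $B$ all elements $i$ with $c_i\le0$. The resulting members of $\mathcal F$ have $c$-weight at least $1$. The exchange property produces a member of weight greater than $1$, a contradiction. ∎

### 5.2. Proof of Theorem 3

The normalized absolute values of the homogeneous coordinates map $\mathbb{CP}^{n-1}$ to $\Delta$, with tori as fibers. We put a grid on the fiber over each vertex of $\mathcal T$. We then fill in the rest of the space without new vertices, using a periodic version of the Cayley trick (see [HRS] for the usual version).

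**A model of projective space.** Identify the vertices of $\mathcal T$ with the sets $A$. Describe a point $r\in\Delta$ by its barycentric coordinates $t=(t_A)$ in $\mathcal T$. The support of $r$ is $I(t)=\bigcup_{t_A>0}A$.

For each $A$, with $a=\min A$, define
$$\rho_A:\mathbb R^n\to\mathbb R^{A\setminus\{a\}},\qquad \rho_A\phi=(\phi_i-\phi_a)_{i\in A\setminus\{a\}}.$$
Put $Q_t=\sum_At_A\rho_A^{\mathsf T}\rho_A$. This matrix is positive semidefinite. The sets $A$ with $t_A>0$ pairwise intersect, so $\ker Q_t$ consists exactly of the vectors that are constant on $I(t)$.

Let $Y=\{(t,y):t\in|\mathcal T|,\ y\in\operatorname{im}Q_t\}$. The group $\mathbb Z^n$ acts on $Y$ by the linear maps $(t,y)\mapsto(t,y+Q_t\lambda)$. The formula
$$\Theta(t,Q_t\phi)=\big[r_1e^{2\pi\mathrm i\phi_1}:\dots:r_ne^{2\pi\mathrm i\phi_n}\big]$$
gives a well-defined surjection $Y\to\mathbb{CP}^{n-1}$ whose fibers are exactly the orbits.

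**A decomposition of $Y$ into polytopes.** Let $P_A=\frac1{10}\mathbb Z^{A\setminus\{a\}}$. For $p\in P_A$, the *site* $(A,p)$ is the point $(e_A,\rho_A^{\mathsf T}p)\in Y$, where $e_A$ is the coordinate vector of $A$. For a simplex $\sigma$ of $\mathcal T$ and $\phi\in\mathbb R^n$, define the *cell*
$$C(\sigma,\phi)=\operatorname{conv}\{(A,p):\ A\in\sigma,\ p\text{ is a nearest point of }P_A\text{ to }\rho_A\phi\}\subseteq Y.$$

Put
$$\psi_A(\phi)=\max_{p\in P_A}\Big(\langle\rho_A\phi,p\rangle-\tfrac12|p|^2\Big)=\tfrac12|\rho_A\phi|^2-\tfrac12\operatorname{dist}(\rho_A\phi,P_A)^2.$$
The linear function
$$\ell(t,y)=\langle\phi,y\rangle-\sum_At_A\psi_A(\phi)-\sum_{A\notin\sigma}t_A$$
is at most $|p|^2/2$ at each site $(A,p)$. Equality holds exactly at the sites defining $C(\sigma,\phi)$. If $\ell'$ is the corresponding function for a second cell, then $\ell-\ell'$ is nonnegative on the first cell and nonpositive on the second. On each of them, its zero set is the convex hull of their common defining sites. So any two cells meet in a common face.

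The cells cover $Y$. Indeed, for $(t,y)\in Y$, the convex function $\phi\mapsto\sum t_A\psi_A(\phi)-\langle y,\phi\rangle$ is invariant under $\ker Q_t$ and grows quadratically modulo this kernel. At a minimizer $\phi$ we have $y\in\sum t_A\,\partial\psi_A(\phi)$. The subdifferential $\partial\psi_A(\phi)$ is the convex hull of the vectors $\rho_A^{\mathsf T}p$ with $p$ nearest to $\rho_A\phi$. Thus $(t,y)\in C(\sigma,\phi)$, where $\sigma=\{A:t_A>0\}$.

**The map $\Theta$ is continuous on each cell.** Let $(t^k,y^k)\to(t,y)$ within a cell. Write
$$y^k=Q_{t^k}\phi^k=\sum_At_A^k\rho_A^{\mathsf T}z_A^k,$$
where the vectors $z_A^k$ are bounded. Take the inner product with $\phi^k$ and apply Cauchy–Schwarz. This shows that $\sum_At_A^k|\rho_A\phi^k|^2$ is bounded. Consequently $(t_A-t_A^k)\rho_A\phi^k\to0$ for every $A$, whether or not $t_A=0$. Hence $Q_t\phi^k\to y$.

So the restriction of $\phi^k$ to $I(t)$ converges, modulo constants, to that of a solution of $Q_t\phi=y$. The coordinates $r_i^k$ with $i\notin I(t)$ tend to zero. Therefore $\Theta(t^k,y^k)\to\Theta(t,y)$.

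**The quotient is a simplicial complex.** An element $\lambda\in\mathbb Z^n$ sends $(A,p)$ to $(A,p+\rho_A\lambda)$, and sends $C(\sigma,\phi)$ to $C(\sigma,\phi+\lambda)$. There are $10^{|A|-1}$ orbits of sites over $A$, and the vertices of any one cell lie in distinct orbits.

Order the orbits of sites, and take the pulling triangulation in this order. That is, triangulate each face recursively by coning from its first vertex. This gives a $\mathbb Z^n$-invariant triangulation of the cells, without new vertices.

We claim that two simplices with the same set of vertex orbits differ by an element of $\mathbb Z^n$. Write their vertex sets as
$$\{(A_j,p_j)\}_j\subseteq C(\sigma,\phi),\qquad \{(A_j,p_j+\nu_j)\}_j\subseteq C(\sigma',\phi+\xi),$$
where the $\nu_j$ are integer vectors. A nearest grid point is within $1/20$ in each coordinate, so
$$\|\rho_{A_j}\xi-\nu_j\|_\infty\le\tfrac1{10}.$$
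Hence $\xi_i-\xi_{i'}$ is within $2/10$ of an integer whenever $i,i'\in A_j$.

Add a constant to $\xi$ so that it vanishes at some element of $A_1$. Every $A_j$ meets $A_1$. So for each $i\in\bigcup_jA_j$, the number $\xi_i$ is within $4/10$ of an integer $\lambda_i$. Put $\lambda_i=0$ for the other indices. Then $\|\rho_{A_j}\lambda-\nu_j\|_\infty\le9/10$. Both vectors are integral, so $\rho_{A_j}\lambda=\nu_j$ for all $j$. This proves the claim.

Let $K$ be the finite simplicial complex whose faces are the sets of vertex orbits of these simplices. By the claim, the points of $|K|$ correspond bijectively to the orbits in $Y$. So $\Theta$ induces a bijection $|K|\to\mathbb{CP}^{n-1}$. It is continuous on each closed simplex, and is therefore a homeomorphism. By Lemma 8, $K$ has at most $2^{20\sqrt n}$ vertices. ∎

## References

[AAK] K. Adiprasito, S. Avvakumov, R. Karasev, *A subexponential size triangulation of $\mathbb RP^n$*, Combinatorica 42 (2022), 1–8.

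[AM] P. Arnoux, A. Marin, *The Kühnel triangulation of the complex projective plane from the view point of complex crystallography, II*, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991), 167–244.

[DS] B. Datta, J. Spreer, *Simplicial cell decompositions of $\mathbb{CP}^n$*, arXiv:2401.09891.

[FH+] F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, *A topological Figiel–Lindenstrauss–Milman theorem and its applications*, arXiv:2609.10402, version of September 17, 2026.

[FPP] P. Frankl, J. Pach, D. Pálvölgyi, *Exchange properties of finite set-systems*, arXiv:2103.14358.

[Hl] E. Hlawka, *Zur Geometrie der Zahlen*, Math. Z. 49 (1943), 285–312.

[HRS] B. Huber, J. Rambau, F. Santos, *The Cayley trick, lifting subdivisions and the Bohne–Dress theorem on zonotopal tilings*, J. Eur. Math. Soc. 2 (2000), 179–198.

[KL] W. Kühnel, G. Lassmann, *Combinatorial $d$-tori with a large symmetry group*, Discrete Comput. Geom. 3 (1988), 169–176.

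[KW] M. Karoubi, C. Weibel, *On the covering type of a space*, Enseign. Math. 62 (2016), 457–474.

[LLN] S. Lee, G. Lim, E. Nevo, *The minimum size of the 3-dimensional torus*, arXiv:2611.15358.

[Lu] F. H. Lutz, *Triangulated manifolds with few vertices: combinatorial manifolds*, arXiv:math/0506372.

[Mi] J. Milnor, *Morse Theory*, Princeton University Press, 1963.

[Po] G. Poltyrev, *On coding without restrictions for the AWGN channel*, IEEE Trans. Inform. Theory 40 (1994), 409–417.

[Sm] S. Smale, *A Vietoris mapping theorem for homotopy*, Proc. Amer. Math. Soc. 8 (1957), 604–610.
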